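\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\LO}{LO}
\newcommand{\vs}{\vspace{0.3cm}}

\begin{document}

\title{On hyperbolic groups with finitely generated positive cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct non-elementary hyperbolic groups carrying a left order whose positive cone is finitely generated as a semigroup. In particular, a non-elementary hyperbolic group can have an isolated left order. The examples are explicit one-relator free-by-cyclic groups. As a first step, we show that the group of every fibered knot has a finitely generated positive cone.
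\end{abstract}

\section{Introduction}

A \emph{positive cone} in a group $G$ is a subsemigroup $P$ with $G=P\sqcup P^{-1}\sqcup\{1\}$. Positive cones correspond to left-invariant total orders, through the rule $f<g \Leftrightarrow f^{-1}g\in P$, and they form a compact space $\LO(G)$. An order is \emph{isolated} in this space when finitely many inequalities determine it. This is the case if its positive cone is finitely generated as a semigroup.

Tararin classified the groups with finitely many left orders (see \cite{KM}), and Clay, Mann and Rivas \cite{CMR} did the same for circular orders. All of these groups are solvable. The wider problem is to understand which groups have even one isolated order. By work of Mann and Rivas \cite{MR}, it amounts to asking which groups have strongly rigid actions on one-manifolds.

Finitely generated positive cones were found in braid groups by Dubrovina and Dubrovin \cite{DD}, and in torus knot groups and various amalgams by Navas \cite{Na2}, Ito \cite{It1,It2} and Dehornoy \cite{De}. For $n\ge2$, the group $F_n\times\Z$ has an isolated order exactly when $n$ is even \cite{MR,MMRT}, and $F_2\times \Z$ has a finitely generated positive cone \cite{Su}.

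In negative curvature, the known results point the other way. There are no isolated left orders on non-Abelian free groups \cite{Mc,Na1}, on free products \cite{Ri}, or on closed hyperbolic surface groups \cite{ABR}. Non-Abelian limit groups have no finitely generated positive cones \cite{AABR}. No positive cone in a free product is the image of a regular language \cite{HS}. Extending an argument of Calegari \cite{Ca}, Su \cite{Su} proved that no positive cone in a finitely generated acylindrically hyperbolic group is the image of a regular language \emph{of quasi-geodesics}. To our knowledge, it has remained open whether a non-elementary hyperbolic group can have an isolated left order, a regular positive cone, or a finitely generated one. We show that all three occur.

\vs
\noindent{\bf Theorem A.} {\em For every even $d\geq 4$, the group
$$G_d=\langle x_1,\ldots,x_d,t \mid tx_it^{-1}=x_ix_{i+1}\ \ (1\le i<d),\quad tx_dt^{-1}=x_dx_1x_2\rangle$$
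is non-elementary hyperbolic and has a finitely generated positive cone. In particular, $\LO(G_d)$ has an isolated point.}
\vs

Eliminating $x_2,\ldots,x_d$ gives a presentation of $G_d$ with two generators and one relator. Since a finitely generated semigroup is the image of a regular language, Theorem A also shows that the quasi-geodesic hypothesis cannot be removed from Su's theorem. A simpler form of the argument applies to knots, including the hyperbolic fibered ones.

\vs
\noindent{\bf Theorem B.} {\em The group of any fibered knot in an integer homology $3$-sphere has a finitely generated positive cone.}
\vs

Theorem A comes from a general result on free-by-cyclic groups. Let $F$ be a free group with a basis $X=A\sqcup B$. A \emph{move} consists of choosing $a\in A$ and $b\in B$ and replacing one of them by $ab$ or $ba$. The new element is put in the same part as the one it replaces. Call an automorphism $\varphi$ \emph{bipartite} if a nonempty sequence of moves takes $(A,B)$ to $(\varphi(A),\varphi(B))$. This is a free group analog of the sign condition in Penner's construction of pseudo-Anosov maps \cite{Pe}. We write $\det\varphi$ for the determinant of $\varphi$ on the Abelianization.

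\vs
\noindent{\bf Theorem C.} {\em Suppose that $F$ has finite rank $d$ and $|A|,|B|\ge 2$. If $\varphi$ is bipartite and $\det\varphi=(-1)^d$, then $F\rtimes_\varphi\Z$ has a finitely generated positive cone.}
\vs

Our starting point is the idea, due to \cite{MR} and developed in \cite{MMRT}, of obtaining isolated orders from ping-pong with a single orbit of gaps. For $F_n\times\Z$, a central translation spreads finitely many ping-pong conditions over the whole line. Theorem B replaces this translation by the monodromy. However, an automorphism of $F$ coming from a surface has a periodic conjugacy class, so its mapping torus contains $\Z^2$. To avoid this, we realize each move on a surface of its own, and splice the corresponding actions together along the line. The bipartite condition makes the splicing possible.

We do not treat closed $3$-manifolds, or arbitrary automorphisms.

\begin{quest}
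Does some closed hyperbolic $3$-manifold group have an isolated left order? Exactly which free-by-cyclic groups have one?
\end{quest}

\paragraph{Outline.} Section \ref{sec prelim} gives a criterion for finite generation of a positive cone and the facts we need about ping-pong. Theorem B is proved in Section \ref{sec knots}. Section \ref{sec main}, the main part of the paper, contains the proof of Theorem C. In Section \ref{sec hyp} we deduce Theorem A.

\section{Preliminaries}\label{sec prelim}

All actions on ordered sets preserve the order, and actions on $\R$ are by homeomorphisms.

\subsection{A criterion for finite generation}

\begin{prop}\label{prop criterion}
Let $G$ act transitively on a totally ordered set $\Omega$, and suppose that the stabilizer of $p\in\Omega$ is an infinite cyclic group $\langle h\rangle$. Suppose there is a $G$-invariant set of pairs $(u,v)$ with $u<v$, called \emph{edges}, such that
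\begin{enumerate}
\item[(a)] there are finitely many $G$-orbits of edges;
\item[(b)] any two points $u<v$ are joined by a finite increasing chain of edges;
\item[(c)] $hv<v$ whenever $(p,v)$ or $(v,p)$ is an edge.
\end{enumerate}
Then the positive cone $P=\{g\mid gp>p\}\cup\{h^k\mid k\geq 1\}$ is finitely generated.
\end{prop}

\begin{proof}
Choose a finite set $E\subset G$ so that the pairs $(p,ep)$, $e\in E$, represent the orbits of edges. By (b), every $g$ with $gp>p$ can be written
\begin{equation}\label{eq word}
g=h^{m_0}e_1h^{m_1}\cdots e_sh^{m_s},\qquad s\ge1,\quad e_i\in E,\quad m_i\in\Z .
\end{equation}
Applying (c) to the edges $(p,ep)$ and $(e^{-1}p,p)$ shows that both $a_e=e^{-1}h^{-1}e$ and $b_e=eh^{-1}e^{-1}$ move $p$ upward. Fix expressions \eqref{eq word} for these finitely many elements, and let $R$ bound the absolute values of the exponents that occur.

Let $S\subseteq P$ be the semigroup generated by $h$ and the elements $h^{-2R}eh^{-2R}$, $e\in E$. It contains every word \eqref{eq word} whose exponents are all at least $-2R$. To prove $S=P$, it suffices to show that $h^ieh^j\in S$ for all $e\in E$ and $i,j\in\Z$. As $eh^{-k}=b_e^ke\in S$ for $k\geq1$, this holds when $i\geq 0$. For $i=-k<0$, write the chosen expression for $a_e$ as $we'h^m$ with $e'\in E$. Then
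$$h^{-k}eh^j=ea_e^kh^j=(ea_e^{k-1}w)(e'h^{m+j}).$$
The first factor is a word \eqref{eq word} with exponents at least $-2R$, and the second is in $S$ by the previous case.
\end{proof}

\subsection{Ping-pong labelings}

Let $F$ be a free group with a finite basis $X$, $|X|\geq2$, acting on $\R$. A \emph{labeling} is a right-continuous step function $\lambda:\R\to X^{\pm1}$ with finitely many jumps in each bounded interval. Its maximal intervals of constancy are its \emph{sides}, and an \emph{$x$-side} is a side with label $x$. We call $\lambda$ \emph{consistent at $y$} if
$$\lambda(xy)=x \iff \lambda(y)\neq x^{-1}\qquad\text{for all } x\in X^{\pm1},$$
and \emph{consistent} if this holds at every $y$. The first letter of an infinite reduced word obeys the same rule, and locally this is the only example.

\begin{lem}\label{lem letters}
Suppose $\lambda$ is consistent at $gy$ for all $g\in F$ of length $|g|\le m$. Define $x_1=\lambda(y)$ and $x_{k+1}=\lambda((x_1\cdots x_k)^{-1}y)$. Then $x_1\cdots x_{m+1}$ is reduced. If $\xi$ is any infinite reduced word extending it, then $\lambda(gy)$ is the first letter of $g\xi$ whenever $|g|\leq m$.
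\end{lem}

\begin{proof}
Consistency gives $x_{k+1}\ne x_k^{-1}$. For the second claim we induct on $|g|$, writing $g=xg'$ in reduced form. If $g'\xi$ does not begin with $x^{-1}$, then $\lambda(gy)=x$ by consistency, as required. Otherwise $g=(x_1\cdots x_k)^{-1}$ for $k=|g|$, and $\lambda(gy)=x_{k+1}$ by definition.
\end{proof}

If $q$ is a jump point, $q^-$ and $q^+$ denote the preceding and following jump points. An interval is \emph{tiled} by a family of intervals if it is a finite disjoint union of members of the family.

\begin{lem}\label{lem pingpong}
Let $\lambda$ be a consistent labeling with bounded sides, and let $Q$ be its set of jumps.
\begin{enumerate}
\item If $I$ is an $x$-side, then $x^{-1}I$ is a component of $\{\lambda\neq x^{-1}\}$. In particular it is tiled by sides.
\item If $u<v$ belong to $FQ$, then $[u,v)$ is tiled by $F$-translates of sides.
\item The map $\delta(q)=\lambda(q)^{-1}q$ is a bijection of $Q$, with inverse $q\mapsto\lambda(q^-)^{-1}q$. The $\delta$-orbit of $q\in Q$ is $Fq\cap Q$. If it is infinite, then $q$ has trivial stabilizer in $F$.
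\end{enumerate}
\end{lem}

\begin{proof}
Consistency says that $x$ maps $\{\lambda\ne x^{-1}\}$ onto $\{\lambda=x\}$, which gives (1).

For (2), choose $m$ so that $u,v\in Q_m=\bigcup_{|g|\le m}gQ$. By Lemma \ref{lem letters}, the intervals between consecutive points of $Q_m$ are the maximal intervals on which $x_1,\ldots,x_{m+1}$ are constant. If $J$ is such an interval and $m\ge1$, then by (1), $x_1^{-1}J$ is such an interval for $m-1$. By induction, $J$ is a translate of a side.

For (3), let $x=\lambda(q)$. By (1), $\delta(q)$ is the right endpoint of an $x^{-1}$-side, so the second map takes $\delta(q)$ back to $q$. The other composition is symmetric. Now apply a reduced word to $q$, one letter at a time. If a letter $x$ is applied to a point outside the closure of every $x^{-1}$-side, the image is interior to an $x$-side. For the same reason, all later images are then interior to sides. Hence a reduced word taking $q$ into $Q$ consists of steps of $\delta$ and $\delta^{-1}$. Being reduced, it uses only one of the two.
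\end{proof}

We also need to change basis. Let $x,w\in X^{\pm1}$ with $w\ne x^{\pm1}$, and let $X'$ be the basis obtained by replacing $x$ by $x'=xw$ (and $x^{-1}$ by $x'^{-1}$). Moves and their inverses have this form. The \emph{transform} of a labeling $\lambda$ is the labeling
\begin{equation}\label{eq transform}
\lambda'(y)=\begin{cases}
x' &\text{if }\lambda(y)=x,\\
w &\text{if }\lambda(y)=x^{-1},\\
x'^{-1} &\text{if }\lambda(y)=w^{-1}\text{ and }\lambda(wy)=x^{-1},\\
\lambda(y)&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lem}\label{lem transform}
\begin{enumerate}
\item If $\lambda$ is consistent at $gy$ for all $|g|\le3$, then $\lambda'$ is consistent at $y$, and the transform of $\lambda'$ back to $X$ agrees with $\lambda$ at $y$.
\item If $\lambda$ is consistent, each bounded side of $\lambda'$ is tiled by intervals $I$ and $w^{-1}I$, where $I$ ranges over sides of $\lambda$.
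\end{enumerate}
\end{lem}

\begin{proof}
Substituting $x=x'w^{-1}$ shows that \eqref{eq transform} is the rule computing the first letter of an infinite reduced word in the new basis. So the assertions in (1) hold for first letters of infinite words. They involve only the values $\lambda(gy)$ with $|g|\leq 3$, so they follow from Lemma \ref{lem letters}.

For (2), the sides with label different from $w^{-1}$, together with the intervals $w^{-1}I$ for sides $I$ with label different from $w$, partition $\R$. On each of them $\lambda'$ is constant.
\end{proof}

\section{Ordering fibered knot groups}\label{sec knots}

\begin{proof}[Proof of Theorem B]
The group is $\Z$ if the fiber is a disc, so assume that the fiber has genus $\gamma\geq1$. Then $G=F\rtimes_\varphi\langle t\rangle$, where $F$ is the fundamental group of the fiber and $\varphi$ fixes the boundary element $c$. Since $H_1(G;\Z)=\Z$, the map $\varphi_*-1$ is invertible on $H_1(F;\Z)$.

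Give the interior of the fiber a complete hyperbolic metric of finite area. Then $F$ acts on the circle at infinity. The monodromy extends to an orientation-preserving homeomorphism $\bar\varphi$ of this circle, which induces $\varphi$ by conjugation and fixes the parabolic fixed point $\bar p$ of $c$. Let $z$ generate the deck group of $\R\to S^1$, let $p$ be a lift of $\bar p$, and let $\tilde\varphi$ be the lift of $\bar\varphi$ fixing $p$. Lift the action of the free group $F$ to $\R$. Then $\tilde\varphi g\tilde\varphi^{-1}=\varphi(g)z^{\kappa(g)}$ for some homomorphism $\kappa:F\to\Z$. Changing the lift by a homomorphism $\nu:F\to\Z$ adds $\nu-\nu\circ\varphi$ to $\kappa$, so we may assume $\kappa=0$. We have $cp=z^mp$, where $m=\pm(2\gamma-1)$ is the Euler number of the hyperbolic structure.

Let $t$ act as $z^L\tilde\varphi$, where $L\equiv1 \pmod m$ is a large positive integer. This defines an action of $G$ on $\R$. Let $\Omega$ be the preimage of $F\bar p$. Since $c^it^jp=z^{im+jL}p$, the group $G$ is transitive on $\Omega$. The stabilizer of $p$ lies in $\langle c,t\rangle$, so it is generated by $h=c^{-L}t^m$.

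Cut the fiber along ideal arcs into an ideal polygon, and lift the polygon to the hyperbolic plane. Its side pairings form a basis $X$ of $F$. Its vertices divide the circle into arcs labeled by $X^{\pm1}$, and each $x$ maps the complement of the $x^{-1}$-arc onto the $x$-arc. Lifting gives a consistent labeling of $\R$ with $FQ=\Omega$. Its sides are $z^kI_j$, for $k\in\Z$ and $1\le j\le4\gamma$. Take as edges the $G$-translates of the pairs of endpoints of the sides $z^kI_j$ with $|k|\le L$. We check the conditions of Proposition \ref{prop criterion}, of which (a) is clear.

By Lemma \ref{lem pingpong}(2), there is a constant $C$, independent of $L$, such that each $\tilde\varphi^{\pm1}I_j$ is tiled by $F$-translates of sides $z^kI_i$ with $|k|\le C$. Take $L>C$. If $k>L$, then $t^{-1}z^kI_j$ is tiled by translates of sides $z^{k'}I_i$ with $|k'-(k-L)|\le C$, so $|k'|<|k|$. For $k<-L$ use $t$ in place of $t^{-1}$. By induction, every side is tiled by edges, and (b) follows from Lemma \ref{lem pingpong}(2).

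On the line $S^1\setminus\{\bar p\}$, the element $c$ is a translation. As $\bar\varphi^m$ commutes with it, $\bar\varphi^m$ has bounded displacement. So for large $L$, the only fixed point of $h$ in the circle is $\bar p$. Thus $h$ moves all points of $\R\setminus\langle z\rangle p$ in the same direction. The endpoints of an edge have distinct images in the circle, so (c) holds for $h$ or for $h^{-1}$.
\end{proof}

\section{Free-by-cyclic groups with finitely generated positive cones}\label{sec main}

In this section we prove Theorem C. Let $G=F\rtimes_\varphi\langle t\rangle$, with $tgt^{-1}=\varphi(g)$. Let $X_0=X,X_1,\ldots,X_\ell=\varphi(X)$ be the bases given by the sequence of moves. Extend them to bases $X_n=A_n\sqcup B_n$, $n\in\Z$, by setting $X_{n+\ell}=\varphi(X_n)$.

\subsection{Patterns}

\begin{defi}
A \emph{pattern} for a basis $X=A\sqcup B$ is a labeling whose sides are grouped into consecutive \emph{blocks} of types $B,A,B^{-1},A^{-1}$, repeating in this order, such that a block of type $Y$ consists of exactly one $x$-side for each $x\in Y$. For each $k\in\Z$, four consecutive blocks of these types form the $k$th \emph{turn}. We require their left endpoints to be at distance less than $1/8$ from $k$, $k+\frac14$, $k+\frac12$ and $k+\frac34$ respectively.

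Each component of the complement of the $x^{-1}$-sides contains exactly one $x$-side. An action \emph{realizes} the pattern if each $x\in X$ maps each such component onto the $x$-side inside it.
\end{defi}

The same then holds for $x\in X^{-1}$, and the pattern is consistent. Realizing a pattern only prescribes the values of each $x\in X$ at the endpoints of the $x^{-1}$-sides, and does so monotonically. Since $F$ is free, every pattern can be realized.

Call $g\in F$ \emph{tame} for $X$ if it is a positive word in one of the four sets $A^{\pm1}\cup B^{\pm1}$, that is, in $B\cup A$, $A\cup B^{-1}$, $B^{-1}\cup A^{-1}$ or $A^{-1}\cup B$.

\begin{lem}\label{lem tame}
\begin{enumerate}
\item In an action realizing a pattern for $X$, tame elements move every point by less than $2$.
\item Every element of $\mathcal T=\bigcup_m X_m^{\pm1}$ is tame for every $X_n$.
\end{enumerate}
\end{lem}

\begin{proof}
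Each of the four sets is the union of the types of two adjacent blocks. Its elements map the union of two such blocks into itself. These unions form a sequence of intervals, and the convex hull of any two consecutive ones has length less than $2$. This gives (1).

If $m\ge n$, the elements of $X_m$ are positive words in $A_n\cup B_n$. If a move replaces $a$ by $a'$, then $a=a'b^{-1}$ or $b^{-1}a'$. If it replaces $b$ by $b'$, then $b^{-1}=b'^{-1}a$ or $ab'^{-1}$. So for $m\leq n$, the elements of $A_m\cup B_m^{-1}$ are positive words in $A_n\cup B_n^{-1}$. Inverses of tame elements are tame, and (2) follows.
\end{proof}

The next lemma expresses the fact that a single move is a handle slide on a suitable surface.

\begin{lem}\label{lem slide}
Let $X'$ be obtained from $X$ by a move, written as $x'=xw$. There are a $1$-periodic pattern $\mu$ for $X$ and an action $f$ commuting with $y\mapsto y+1$, such that the transform $\mu'$ is a pattern for $X'$ and $f$ realizes both $\mu$ and $\mu'$. Each $x$-side of $\mu$ is an $x'$-side of $\mu'$, occupying the same place in the same turn.
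\end{lem}

\begin{proof}
Suppose first that $x=a\in A$ and $w=b\in B$. Put the ends of the blocks at the points of $\frac14\Z$. Put $b$ first in its block, $b^{-1}$ last in its block, and $a^{-1}$ last in its block. Choose $f(b)$ to realize this periodically, so that $b^{-1}(k)=k-\frac14$. Then take the $a^{-1}$-sides to be $[k-\epsilon,k)$ with $\epsilon$ small, and realize the other generators periodically.

By \eqref{eq transform}, passing to $\mu'$ has three effects. The $a$-sides are renamed, each $a^{-1}$-side is absorbed into the $b$-side following it, and the final piece $b^{-1}[k-\epsilon,k)$ of each $b^{-1}$-side becomes an $a'^{-1}$-side. This piece is the first side of the new block of type $A'^{-1}$. So $\mu'$ is a pattern for small $\epsilon$.

By Lemma \ref{lem transform}, $\mu'$ is consistent. Hence each $v\in X'$ maps each component of $\{\mu'\neq v^{-1}\}$ onto some $v$-side. Such a component contains an interval $[k,k+\frac12)$, which $v$ maps into itself because $v$ is a positive word in $X$. Thus the $v$-side lies in the component, and $f$ realizes $\mu'$.

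The other three kinds of move follow by two symmetries of the definition: translate by $\frac12$ and invert all letters, or reflect by $y\mapsto\frac12-y$ and exchange $A$ with $B$.
\end{proof}

\subsection{Splicing actions on the line}

For each $n$, let $f_n$ be an action given by Lemma \ref{lem slide} for the move from $X_n$ to $X_{n+1}$. It comes with a pattern for each of these two bases.

\begin{constr}\label{constr}
Choose integers $\alpha_n<\beta_n$ with $\alpha_{n+1}=\beta_n+200$, and write
$$N_n(s)=[\alpha_n-s,\ \beta_n+s].$$
Choose a pattern $\mu_n$ for $X_n$ whose $k$th turn is that of $f_{n-1}$ for $k<\alpha_n$, and that of $f_n$ for $k\ge\beta_n$. The remaining turns form the $n$th \emph{seam}. Their number, and the order of the labels in their blocks, are arbitrary for now. Realize $\mu_n$ by an action $\rho_n$ such that, for $x\in X_n$,
$$\rho_n(x)=f_{n-1}(x)\ \text{ on }(-\infty,\alpha_n-5],\qquad \rho_n(x)=f_n(x)\ \text{ on }[\beta_n+5,\infty).$$
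This is possible because the values prescribed by $\mu_n$ outside $N_n(3)$ are those of $f_{n-1}(x)$ and $f_n(x)$. We make all choices periodically: the data of index $n+\ell$ are obtained from those of index $n$ by applying $\varphi$ to group elements and translating the line by $T=\alpha_\ell-\alpha_0$.
\end{constr}

\begin{prop}\label{prop action}
There is an action of $G$ on $\R$ in which $t$ is the translation by $T$ and every $g\in\mathcal T$ agrees with $\rho_n(g)$ on $N_n(190)$, for all $n$. Each $g\in \mathcal T$ moves every point by less than $2$, and agrees with $f_n(g)$ on $[\beta_n+10,\beta_n+190]$.
\end{prop}

\begin{proof}
Let $g\in\mathcal T$, and evaluate it at $y$ one letter at a time, as a tame word in $X_n$. By Lemma \ref{lem tame}, all intermediate points lie within $2$ of $y$. So $\rho_n(g)=f_n(g)$ on $[\beta_n+10,\infty)$. Using $X_{n+1}$ instead gives $\rho_{n+1}(g)=f_n(g)$ on $(-\infty,\beta_n+190]$. Hence the restrictions of $\rho_n(g)$ to the intervals $N_n(190)$ agree on overlaps, and define a homeomorphism $\bar g$ of $\R$ moving points by less than $2$.

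The $2$-neighborhood of any point lies in a single $N_n(190)$. Therefore $g\mapsto\bar g$ respects inverses, and $\overline{g_1g_2}=\bar g_1\bar g_2$ whenever $g_1,g_2,g_1g_2\in\mathcal T$. Let $F$ act by $x\mapsto\bar x$ for $x\in X_0$. By induction on $|n|$, every $g\in X_n$ acts as $\bar g$. By periodicity, translation by $T$ conjugates $\bar g$ to $\overline{\varphi(g)}$.
\end{proof}

From now on we use this action. Near the $n$th seam it plays ping-pong in the basis $X_n$. We show that it does so everywhere, although the resulting labeling need not be a pattern.

\begin{prop}\label{prop labelings}
There are consistent labelings $\lambda_n$ for the bases $X_n$ such that $\lambda_n=\mu_n$ on $N_n(150)$, the labelings $\lambda_n$ and $\lambda_{n+1}$ are transforms of each other, and $\lambda_{n+\ell}(ty)=\varphi(\lambda_n(y))$. All their sides have length less than $4$.
\end{prop}

\begin{proof}
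Set $\lambda_n=\mu_n$ on $N_n(150)$. To the right of this interval, define $\lambda_n$ as the transform of $\lambda_{n+1}$, and to the left as the transform of $\lambda_{n-1}$. This recursion terminates. Indeed, if $y$ is to the right of $N_n(150)$, we need $\lambda_{n+1}$ only at points within $2$ of $y$. These lie in $N_{n+1}(150)$ or to its right, at a distance smaller by at least $198$. The same holds on the left. The relation with $t$ follows from periodicity.

Between the seams $n$ and $n+1$, the patterns $\mu_n$ and $\mu_{n+1}$ are those of $f_n$, which are transforms of each other. By Proposition \ref{prop action}, it follows that
\begin{equation}\label{eq overlap}
\begin{array}{l}
\lambda_n\text{ is the transform of }\lambda_{n+1}\text{ on }[\beta_n+52,\infty),\\
\lambda_{n+1}\text{ is the transform of }\lambda_n\text{ on }(-\infty,\beta_n+148].
\end{array}
\end{equation}
In particular the definitions agree near the ends of $N_n(150)$, and each $\lambda_n$ is a labeling.

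On $N_n(148)$, the labeling $\lambda_n$ is consistent because $\rho_n$ realizes $\mu_n$. At a point $y$ further right, \eqref{eq overlap} and Lemma \ref{lem transform}(1) show that it is consistent provided $\lambda_{n+1}$ is consistent within distance $6$ of $y$. The same induction as before, and its mirror image, give consistency everywhere. The second assertion of Lemma \ref{lem transform}(1) now extends each line of \eqref{eq overlap} to all of $\R$.

Finally, by consistency, every label other than $\lambda_n(y)^{-1}$ occurs at distance less than $2$ from $y$. So no side has length $4$ or more.
\end{proof}

\subsection{Edges and stabilizers}

Let $Q_n$ be the set of jumps of $\lambda_n$, and $\delta_n$ the map of Lemma \ref{lem pingpong}(3). Lemma \ref{lem transform}(2) gives, for either $m=n+1$ or $m=n-1$:
\begin{equation}\label{eq refine}
\text{each side of $\lambda_n$ is tiled by intervals $gI$, with $I$ a side of $\lambda_m$ and $g\in\mathcal T\cup\{1\}$.}
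\end{equation}
Hence $\Omega=FQ_n$ does not depend on $n$, and is $G$-invariant. An \emph{edge} is a pair $(gq,gq^+)$, where $g\in F$ and $q,q^+$ are consecutive points of $Q_n\cap N_n(110)$ for some $n$. We identify it with the interval $[gq,gq^+)$.

\begin{lem}\label{lem edges}
The edges satisfy conditions (a) and (b) of Proposition \ref{prop criterion}.
\end{lem}

\begin{proof}
Invariance under $G$ and condition (a) follow from periodicity. By Lemma \ref{lem pingpong}(2), it remains to tile every side of every $\lambda_n$ by edges. Suppose a side of $\lambda_n$ extends a distance $D>0$ to the right of $N_n(110)$. By \eqref{eq refine}, it is tiled by translates of sides of $\lambda_{n+1}$ lying in its $2$-neighborhood. These lie to the right of $\beta_n+104$. So each is contained in $N_{n+1}(110)$, or extends at most $D-198$ to its right. Induction concludes the argument, and the left is symmetric.
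\end{proof}

\begin{lem}\label{lem orbits}
The action of $F$ on $\Omega$ is free. For every $F$-orbit $O\subseteq\Omega$ and every $n$, the set $O\cap Q_n\cap N_n(140)$ consists of consecutive iterates $q>\delta_n q>\delta_n^2q>\cdots$, and meets every closed subinterval of $N_n(140)$ of length $2$.
\end{lem}

\begin{proof}
On $Q_n\cap N_n(145)$ we may compute in the pattern $\mu_n$. There $\delta_n$ takes the left endpoint of an $x$-side to the right endpoint of the preceding $x^{-1}$-side. Since these sides are not adjacent, $\delta_n q<q<\delta_n^{-1}q$. Moreover, $\delta_n^{\pm1}$ moves every point of $Q_n$ by less than $2$.

Thus the forward orbit of a point of $Q_n\cap N_n(140)$ decreases until it passes $\alpha_n-145$, and afterward stays below $\alpha_n-143$. The backward orbit behaves symmetrically. By Lemma \ref{lem pingpong}(3), if $O$ meets $Q_n\cap N_n(140)$ at all, then $F$ acts freely on $O$ and the intersection is as stated.

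By Lemma \ref{lem edges}, $O$ contains an endpoint of an edge, so this happens for some $n$. Then $O\cap Q_n$ has a point within $2$ of $\beta_n+100$. By \eqref{eq refine}, $O\cap Q_{n+1}$ has a point within $4$ of $\beta_n+100$, hence in $N_{n+1}(140)$. We pass from $n$ to $n-1$ in the same way.
\end{proof}

\begin{lem}\label{lem parabolic}
Suppose $h\in Ft^{-k}$ fixes $p\in\Omega$, where $k\geq2$. Then $hv<v$ whenever $(p,v)$ or $(v,p)$ is an edge.
\end{lem}

\begin{proof}
Let $O_n=Fp\cap Q_n\cap N_n(140)$. For $q\in O_n$, let $g\in F$ be the unique element with $gq=p$, and set
$$L_n(q)=gq^-,\qquad R_n(q)=gq^+,$$
where $q^\pm$ are the neighbors of $q$ in $Q_n$. Both functions are strictly increasing on $O_n$. To see this, put $x=\lambda_n(q)$. The interval $x^{-1}[q,q^+)$ is a union of several sides starting at $\delta_nq$, and $x[(\delta_nq)^-,\delta_nq)$ is a union of several sides ending at $q$. So $x(\delta_nq)^+<q^+$ and $x(\delta_nq)^-<q^-$. As $gx\,\delta_n q=p$, the claim follows from Lemma \ref{lem orbits}.

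Next, suppose that $q\in O_n\cap N_n(110)$ and $q'\in O_{n+1}\cap N_{n+1}(110)$ satisfy $q'\ge q+20$. The interval $J=[q,q']\cap N_n(140)\cap N_{n+1}(140)$ has length at least $20$. Take $q_1\in O_{n+1}$ within $2$ of its midpoint. The first tile of the side $[q_1,q_1^+)$ in \eqref{eq refine} gives $q_0\in O_n$ within $2$ of $q_1$ with $R_n(q_0)\le R_{n+1}(q_1)$. Hence
$$R_n(q)<R_n(q_0)\le R_{n+1}(q_1)<R_{n+1}(q').$$
Starting instead with $q_0\in O_n$ near the midpoint, and using the last tile of $[q_0^-,q_0)$, gives $L_n(q)<L_{n+1}(q')$.

Now let $m\ge n+2$. Passing through a point of $O_j\cap[\alpha_j,\alpha_j+2]$ for each $n<j<m$, we obtain
$$R_n(q)<R_m(q'),\qquad L_n(q)<L_m(q')$$
for all $q\in O_n\cap N_n(110)$ and $q'\in O_m\cap N_m(110)$. A point $v$ as in the statement is $R_n(q)$ or $L_n(q)$ for some such $n$ and $q$. Then $h^{-1}v$ is $R_{n+k\ell}(t^kq)$ or $L_{n+k\ell}(t^kq)$ respectively, so $h^{-1}v>v$.
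\end{proof}

\subsection{Finishing the proof of Theorem C}

It remains to make $G$ transitive on $\Omega$. This is where we use the seams and the determinant.

\begin{prop}\label{prop transitive}
There are exactly $d-1$ orbits of $F$ in $\Omega$. The seams can be chosen so that $t$ permutes them cyclically.
\end{prop}

\begin{proof}
The \emph{letter} of a side of $\lambda_n$ is the element $x\in X_n$ such that its label is $x^{\pm1}$. Let $I\subset N_n(110)$ be a side. For each $x\in X_n$ other than the letter of $I$, one step of $\delta_n$ goes from the nearest side with letter $x$ on the right of $I$ to the nearest such side on the left. These are all the steps passing over $I$, and by Lemma \ref{lem orbits} each $F$-orbit makes exactly one of them. Sending $x$ to the corresponding orbit, and the letter of $I$ to an extra symbol $*$, defines a bijection
$$\Phi_I:X_n\to (F\backslash\Omega)\cup\{*\}.$$
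This proves the first assertion. We record how $\Phi_I$ varies.

If $I'$ is the side following $I$, and their letters are $x$ and $v$, then
\begin{equation}\label{eq transposition}
\Phi_{I'}=\Phi_I\circ(x\ v).
\end{equation}
Indeed, each of the two maps sends the letter of its own side to $*$ and that of the other side to the orbit of the common endpoint. The remaining values do not change.

Identify $X_n$ with $X_{n+1}$ by matching the replaced element with its replacement, and write the move as $x'=xw$. An $x$-side $I$ of $\lambda_n$ near $\beta_n+100$ is also an $x'$-side of $\lambda_{n+1}$, in the same place of the same turn. The two resulting maps $\Phi_I$ are equal. They agree on the letter of $I$. They agree on all letters not involved in the move, because the sides with those letters are unchanged. Being bijections, they agree on the remaining letter as well.

Let $I$ be the first side of turn $\alpha_0$ of $\lambda_0$. Travel from $I$ to the side $tI$ of $\lambda_\ell$, one side at a time, changing basis as above near each $\beta_n+100$. This takes $2dT$ steps. If $\iota:X_0\to X_\ell$ is the composite identification, then \eqref{eq transposition} gives $\Phi_{tI}\circ\iota=\Phi_I\circ\theta$, where $\theta$ is a product of $2dT$ transpositions. On $X_0$ we have $\varphi=\iota\circ\sigma$ for a permutation $\sigma$. Since moves have determinant $1$, the sign of $\sigma$ is $\det\varphi=(-1)^d$. By periodicity,
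$$t\circ\Phi_I=\Phi_{tI}\circ\varphi=\Phi_I\circ\theta\sigma,$$
where $t$ fixes $*$. Thus $t$ acts on $F\backslash\Omega$ with sign $(-1)^d$, the sign of a $(d-1)$-cycle.

Fix $b_0\in B$, the seams of index $1,\ldots,\ell-1$, and a last turn for seam $0$ beginning with $b_0$. Let the preceding turns of seam $0$ be $u_1,\ldots,u_m$, each beginning with $b_0$. Then
$$\theta=\theta(u_1)\cdots\theta(u_m)\,\theta_*,$$
where $\theta_*$ is independent of $m$ and the $u_i$. Here, for a turn $u$ with successive letters $b_0,v_1,\ldots,v_{2d-1}$,
$$\theta(u)=(b_0\ v_1)(v_1\ v_2)\cdots(v_{2d-1}\ b_0).$$
This is an even permutation fixing $b_0$. To finish, it suffices to show that the $\theta(u)$ generate the alternating group on $X\setminus\{b_0\}$. As that group is finite, they then generate it as a semigroup, and we can make $\theta\sigma$ a $(d-1)$-cycle.

Take distinct $a_1,a_2\in A$, and $b\in B\setminus\{b_0\}$. Choose $u$ whose third block ends with $b^{-1}$ and whose fourth begins with $a_1^{-1},a_2^{-1}$. Let $u'$ be obtained by exchanging these last two labels. Let $v$ be the next letter, which is $b_0$ if $|A|=2$. The transpositions after the one reaching $v$ do not involve $a_1,a_2,b$, and
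$$\big[(b\ a_1)(a_1\ a_2)(a_2\ v)\big]^{-1}(b\ a_2)(a_2\ a_1)(a_1\ v)=(a_1\ a_2\ b).$$
Hence $\theta(u)^{-1}\theta(u')=(a_1\ a_2\ b)$. Since $|A|,|B|\ge2$, these $3$-cycles generate the alternating group.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose the seams as in Proposition \ref{prop transitive}, so that $G$ is transitive on $\Omega$. As $F$ acts freely, the stabilizer of $p\in\Omega$ is infinite cyclic, generated by an element $h\in Ft^{-(d-1)}$. Lemmas \ref{lem edges} and \ref{lem parabolic} verify the hypotheses of Proposition \ref{prop criterion}.
\end{proof}

\section{The groups $G_d$ are hyperbolic}\label{sec hyp}

We use two standard results on an automorphism $\varphi$ of a finitely generated free group $F$. Brinkmann \cite{Br} proved that if no positive power of $\varphi$ fixes a nontrivial conjugacy class, then $F\rtimes_\varphi\Z$ is hyperbolic. Bestvina and Handel \cite[Theorem 4.1]{BH} proved that if $\varphi$ fixes a nontrivial conjugacy class, and no positive power of $\varphi$ preserves the conjugacy class of a nontrivial proper free factor, then the outer class of $\varphi$ is induced by a homeomorphism of a compact surface with one boundary component.

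\begin{proof}[Proof of Theorem A]
Let $A$ consist of the $x_i$ with $i$ odd, and $B$ of those with $i$ even. Replace $x_i$ by $x_ix_{i+1}$ for $i=1,\ldots,d-1$ in turn, and then $x_d$ by $x_d(x_1x_2)$. These are moves, since $d$ is even. So $G_d=F\rtimes_\varphi\Z$ with $\varphi$ bipartite and $\det\varphi=1$, and Theorem C gives a finitely generated positive cone. As $G_d$ contains $F$, it only remains to prove that it is hyperbolic.

Let $M$ be the matrix of $\varphi$ on $H_1(F;\Z)$. Then $M-1$ is a companion matrix of $u^d-u-1$, which is irreducible over $\Q$ by Selmer's theorem \cite{Se}. So $M$ has irreducible characteristic polynomial $(s-1)^d-s$. Also, $M$ is nonnegative and primitive. Let $\eta>1$ be its Perron eigenvalue. For $k\ge1$, the characteristic polynomial of $M^k$ is a power of the minimal polynomial of $\eta^k$, and $\eta^k$ is a simple root. It is therefore irreducible. In particular, no positive power of $\varphi$ preserves a nontrivial proper free factor up to conjugacy.

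Suppose that $\varphi^k$ fixes a nontrivial conjugacy class. Then it is induced by a homeomorphism of a surface with one boundary component. If the surface is nonorientable, the boundary is a nonzero homology class preserved up to sign. This contradicts irreducibility. If it is orientable, then $M^{2k}$ is symplectic, so some eigenvalue $\zeta$ of $M$ satisfies $\zeta^{2k}=\eta^{-2k}$. Both $\zeta$ and $\zeta^{2k}$ have degree $d$, so $\Q(\zeta)=\Q(\zeta^{2k})\subset\R$. Since $\zeta=(\zeta-1)^d\geq0$, we get $\zeta=\eta^{-1}$. But then
$$\eta^{-1}=(\eta^{-1}-1)^d=\eta^{-d}(\eta-1)^d=\eta^{1-d},$$
which forces $d=2$. Hence $G_d$ is hyperbolic, by Brinkmann's theorem.
\end{proof}

Since $M-1$ is invertible over $\Z$, the commutator subgroup of $G_d$ is free of rank $d$. So the groups $G_d$ are pairwise non-isomorphic.

\end{document}
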